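# A Lower Bound for Real Compositions of Quadratic Forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using the behavior of a composition law on tensor products of symmetric squares, we prove that a product of two sums of $d$ squares is not a sum of fewer than $d^{14/11-o(1)}$ squares of real bilinear forms. The bound holds over every formally real field, and it improves the exponent $6/5$ known for integer coefficients. For formulas satisfying a regularity condition, we raise the exponent to $4/3$.

## Introduction

Hurwitz's problem asks for the sizes $[r,s,n]$ of identities

$$(x_1^2+\dots+x_r^2)(y_1^2+\dots+y_s^2)=f_1^2+\dots+f_n^2$$

in which the $f_k$ are bilinear. The octonions give size $[8,8,8]$, and the Hurwitz–Radon construction gives $[d,d,n]$ with $n=O(d^2/\log d)$. We show that over the real numbers every formula of size $[d,d,n]$ has $n\ge d^{14/11-o(1)}$ (see Thm. 5.1 below). Thus the least $n$ grows faster than linearly, by a power of $d$.

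The published lower bounds over $\mathbb R$ are linear in $d$ (see [S], [HWY2], [RZ]). Arguments that use only the nonsingularity of $f=(f_1,\dots,f_n)$ cannot pass $2d-1$, because multiplication of polynomials is nonsingular. For integer coefficients, Hrubeš, Wigderson and Yehudayoff [HWY2] proved $n=\Omega(d^{6/5})$ by a combinatorial argument. Our theorem improves that exponent and removes the integrality assumption.

The problem depends on the field [ZZ]. Over $\mathbb C$, Hrubeš [H] constructed formulas with $n=O(d^{1.62})$, and a lower bound $d^{1+\epsilon}$ would imply exponential lower bounds for noncommutative circuits [HWY1]. Our proof uses positivity and does not apply over $\mathbb C$. Nor does it determine the exact growth rate over $\mathbb R$.

Our view of the composition law follows the work of Benkart and Pérez-Izquierdo [BP] on quantum octonions. They treat the law as an equality of linear maps on a tensor product of symmetric squares. They also move the product between its three slots, and establish identities by evaluation on a test element. For a general formula there is no group to make the relevant Hom spaces one-dimensional. However, the law still fixes the Gram matrix of $f$ on the symmetric squares, and the odd tensor powers of the remaining part pair to zero with symmetric tensors. This gives an inequality involving three copies of the product (Prop. 2.5). We evaluate it on three test elements, which differ in the order of the copies (Props. 3.4, 4.8, 4.12). The first two evaluations bound the error terms of the third.

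Several other ingredients are familiar. Partial transposes appear in connection with this problem in [H] and [RZ], and Montanaro [M] used them to bound tensor powers. The correspondence in (1.5) is Choi's [C]. The logarithmic passage from projections to arbitrary weights in Lemma 1.7 resembles the one in [BL]. We prove everything needed for Theorem 5.1.

## §1. Preliminaries on Compositions

### Composition matrices

Fix $d\ge2$, and let $A=\mathbb R^r$ and $B=\mathbb R^s$ with $r,s\le d$. We write $p\lesssim q$ if $p\le c(\log 2d)^c q$ for an absolute constant $c$. The norm $\|\cdot\|$ is the Euclidean norm on tensors and the Hilbert–Schmidt norm on linear maps, and $*$ denotes the adjoint.

For a matrix $M$ on $A\otimes B$, put

$$M^\Gamma(a,b;a',b')=M(a,b';a',b).\tag{1.1}$$

If $M$ is symmetric, then so is $M^\Gamma$, and exchanging $a$ with $a'$ has the same effect. Moreover, $\operatorname{tr}(M^\Gamma M')=\operatorname{tr}(MM'^\Gamma)$.

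**Definition 1.2.** *A composition matrix is a symmetric positive semidefinite matrix $J$ on $A\otimes B$ with $J+J^\Gamma=2I$. We set $h(J)=\operatorname{tr}(J^2)/rs$.*

The matrix $C=J-I$ satisfies

$$C(a,b;a',b')=-C(a',b;a,b')=-C(a,b';a',b).\tag{1.3}$$

Thus $C\in\Lambda^2A\otimes\Lambda^2B$. In particular, $\operatorname{tr}J=rs$ and $h(J)\ge1$.

**Proposition 1.4.** *A real formula of size $[r,s,n]$ gives a composition matrix $J$ with $h(J)\ge rs/n$.*

**Proof.** Let $J(a,b;a',b')=\langle f(e_a,e_b),f(e_{a'},e_{b'})\rangle$. Polarizing the formula in both variables gives $J+J^\Gamma=2I$. Since $J$ has rank at most $n$, we have $(rs)^2=(\operatorname{tr}J)^2\le n\operatorname{tr}(J^2)$. ∎

For the octonions, $J$ is $8$ times a projection of rank $8$, and $h(J)=8$.

The compression of $J$ to $A'\otimes B'$, for nonzero subspaces $A'\subseteq A$ and $B'\subseteq B$, is again a composition matrix. We call it a *restriction* of $J$.

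### Completely positive maps

A matrix $M$ on $V\otimes W$ determines a map $\widehat M:\operatorname{End}V\to\operatorname{End}W$ by

$$\widehat M(X)(w,w')=\sum_{v,v'}M(v,w;v',w')X(v,v').\tag{1.5}$$

For a $V\times W$ matrix $z$, write $[z]$ for the map $X\mapsto z^TXz$. If $M$ is positive semidefinite, then $\widehat M=\sum_k[z_k]$ with $\sum_k\|z_k\|^2=\operatorname{tr}M$. Such maps are called *completely positive*.

Completely positive maps are closed under products and adjoints, and $\operatorname{tr}[z]=(\operatorname{tr}z)^2$ for square $z$. Hence the trace of a product of completely positive maps is nonnegative. It cannot decrease when a factor $\widehat M$ is replaced by $\widehat {M'}$ with $M'\ge M$. We call this property *monotonicity*.

For an operator $\Theta$ on $\operatorname{End}V$, define

$$\nu(\Theta)=\max\{\operatorname{tr}(\Theta[S]) : S\ge0,\ \|S\|=1\}.$$

**Lemma 1.6.** *Let $\varphi$ and $\psi$ be linear maps from $\operatorname{End}V$ and $\operatorname{End}W$ to a common Euclidean space. If $\rho\ge0$ on $V\otimes W$, then*

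$$\operatorname{tr}(\varphi^*\psi\widehat\rho)\le(\operatorname{tr}\rho)\,\nu(\varphi^*\varphi)^{1/2}\nu(\psi^*\psi)^{1/2}.$$

**Proof.** We may assume $\widehat\rho=[z]$. By the singular value decomposition, $z=S^{1/2}UT^{1/2}$, where $S,T\ge0$, $\|S\|=\|T\|=\|z\|$, and $U$ is a partial isometry. Then $[z]=[T^{1/2}][U][S^{1/2}]$, and $[U]$ is a contraction. The trace is therefore at most $\|\varphi[S^{1/2}]\|\,\|\psi[T^{1/2}]\|$. Finally, $\|\varphi[S^{1/2}]\|^2=\operatorname{tr}(\varphi^*\varphi[S])\le\|z\|^2\nu(\varphi^*\varphi)$, and likewise for $\psi$. ∎

**Lemma 1.7.** *Let $\Theta$ be completely positive on $\operatorname{End}V$, with $\dim V\le d$. Suppose $\operatorname{tr}(\Theta[E])\le p\operatorname{rank}E$ for every orthogonal projection $E$. Then $\nu(\Theta)\le(1+\log d)\,p$.*

**Proof.** If $\Theta=\sum_k[z_k]$, then $\operatorname{tr}(\Theta[S])=\sum_k(\operatorname{tr}Sz_k)^2$. Its square root is a seminorm in $S$.

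Let $S\ge0$ have norm $1$ and eigenvalues $t_1\ge t_2\ge\cdots$, extended by zeros. Write $S=\sum_i(t_i-t_{i+1})E_i$, where $E_i$ is a projection of rank $i$. The seminorm of $S$ is at most

$$p^{1/2}\sum_i(t_i-t_{i+1})\sqrt i=p^{1/2}\sum_it_i(\sqrt i-\sqrt{i-1})\le p^{1/2}\Big(\sum_{i\le d}\frac1i\Big)^{1/2}.\qquad∎$$

From now on, $J$ is a composition matrix and $F=\widehat J:\operatorname{End}A\to\operatorname{End}B$. If $J'$ is the restriction given by projections $E$ and $E'$, then

$$\operatorname{tr}(J'^2)=\|[E']F[E]\|^2=\operatorname{tr}(F[E]F^*[E']).\tag{1.8}$$

## §2. Three Copies of a Composition

### The parity relation

Take four copies of $A\otimes B$, numbered $0,1,2,3$. Write the $i$th as $V_i\otimes W_i$, where $(V_i,W_i)$ is either $(A,B)$ or $(B,A)$. Let

$$P\in V_0\otimes V_1\otimes V_2\otimes V_3,\qquad Q\in W_0\otimes W_1\otimes W_2\otimes W_3,\qquad \xi=P\otimes Q.$$

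A subscript on a matrix indicates the copy on which it acts, and $\langle M\rangle$ means $\langle\xi,M\xi\rangle$. No matrix will act on copy $3$.

Let $\rho_{ij}$ be the *marginal* of $P$ on $V_i\otimes V_j$, that is, the partial trace of $PP^T$ over the other two factors. Define $\sigma_{ij}$ from $Q$ in the same way. Writing out the indices gives

$$\langle J_iJ_j\rangle=\operatorname{tr}(\widehat\sigma_{ij}^{\,*}F_j\widehat\rho_{ij}F_i^*),\tag{2.1}$$

where $F_i=F$ if $V_i=A$, and $F_i=F^*$ otherwise. We put

$$\mathcal E(P,Q)=\|P\|^2\|Q\|^2+\langle J_0J_1\rangle+\langle J_0J_2\rangle+\langle J_1J_2\rangle.$$

**Proposition 2.2.** *We have $\langle C_i\rangle=0$ and $\langle C_0C_1C_2\rangle=0$. Consequently, $\langle J_iJ_j\rangle=\|\xi\|^2+\langle C_iC_j\rangle$, and $M=3I+C$ satisfies*

$$\langle M_0M_1M_2\rangle\le18\,\mathcal E(P,Q).$$

**Proof.** Exchange the row and column indices in all the $V_i$ simultaneously. This fixes $PP^T$. By (1.3), it changes the sign of a product of an odd number of the $C_i$. This proves the first two assertions, and hence the third. Finally,

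$$\langle M_0M_1M_2\rangle=27\|\xi\|^2+3\sum_{i<j}\langle C_iC_j\rangle=18\|\xi\|^2+3\sum_{i<j}\langle J_iJ_j\rangle.\qquad∎$$

### Test elements

Let $(i,j,k)$ be an ordering of $0,1,2$. Let $B'\subseteq B$ have dimension $s'$, and choose the orthonormal basis of $B$ so that its first $s'$ vectors span $B'$. Our test element is

$$D_{ijk}=\sum_{a,b,\alpha}\ \sum_{\beta\le s'}(e_a\otimes e_\beta)_i\,(e_a\otimes e_b)_j\,(e_\alpha\otimes e_b)_k\,(e_\alpha\otimes e_\beta)_3.\tag{2.3}$$

We take $B'=B$ unless stated otherwise. For $N_0,N_1,N_2\in\{J,J^\Gamma\}$, put $T_{ijk}=\langle D_{ijk},N_0N_1N_2\xi\rangle$. Explicitly,

$$T_{ijk}=\sum N_i(a_i,b_i;a,\beta)\,N_j(a_j,b_j;a,b)\,N_k(a_k,b_k;\alpha,b)\;P\,Q.\tag{2.4}$$

Here $P$ and $Q$ share out the indices $a_l,b_l$ of copy $l\le2$ and the indices $\alpha,\beta$ of copy $3$.

**Proposition 2.5.** $\;T_{ijk}^2\le486\,r^2ss'\,\mathcal E(P,Q)$.

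**Proof.** Since $C\ge-I$, we have $-M\le I\pm C\le M$. Such inequalities persist under tensor products, because

$$2(M\otimes M'\pm N\otimes N')=(M+N)\otimes(M'\pm N')+(M-N)\otimes(M'\mp N').$$

Thus $\mathbf N=N_0N_1N_2$ and $\mathbf M=M_0M_1M_2$ satisfy $-\mathbf M\le\mathbf N\le\mathbf M$. Applying Cauchy–Schwarz to the positive forms $\mathbf M\pm\mathbf N$ gives

$$T_{ijk}^2\le\langle D_{ijk},\mathbf MD_{ijk}\rangle\,\langle\mathbf M\rangle.$$

By (1.3), $M(a,\beta;a',\beta)=3\delta_{aa'}$ and $M(\alpha,b;\alpha,b')=3\delta_{bb'}$. The first factor is therefore $27\,rs'\cdot rs$. The second is bounded by Proposition 2.2. ∎

We will twice use the following case of Cauchy–Schwarz, valid for symmetric $Z$:

$$\operatorname{tr}(JZ^2)\ge(\operatorname{tr}JZ)^2/rs.\tag{2.6}$$

## §3. Properties of Maximal Composition Matrices

In this section we assume that $h$ is a number such that

$$h(J')\le h\quad\text{for every restriction }J'\text{ of }J.\tag{3.1}$$

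This hypothesis is inherited by restrictions. We call $J$ *maximal* if it holds with $h=h(J)$.

**Proposition 3.2.** *For $S\ge0$ on $A$ and $T\ge0$ on $B$,*

$$\|[T^{1/2}]F[S^{1/2}]\|^2=\operatorname{tr}(F[S]F^*[T])\lesssim h\|S\|^2\|T\|^2.\tag{3.3}$$

*Moreover, $\mathcal E(P,Q)\lesssim h\|P\|^2\|Q\|^2$ for all $P$ and $Q$.*

**Proof.** For (3.3), use (1.8) and (3.1), and apply Lemma 1.7 first to $F^*[E']F$ and then to $F[S]F^*$.

By linearity, it suffices to bound (2.1) when $\widehat\rho_{ij}=[z]$ and $\widehat\sigma_{ij}=[z']$ with $\|z\|=\|z'\|=1$. Factor $z$ and $z'$ as in Lemma 1.6. The trace then involves two contractions and two maps of the form $[T^{1/2}]F[S^{1/2}]$, or their adjoints, with $\|S\|=\|T\|=1$. Cauchy–Schwarz and (3.3) bound it by $\lesssim h$. ∎

The first test element bounds the fourth moment of the singular values of $F$.

**Proposition 3.4.** $\;\|F^*F\|\lesssim rs\,h^{1/4}$.

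**Proof.** Take $V_i=A$ for all $i$. Regarding $F^*F$ and $FF^*$ as matrices indexed by pairs, put

$$P(a_0,a_1,a_2,\alpha)=(F^*F)\big((a_0,\alpha),(a_2,a_1)\big),$$

$$Q(b_0,b_1,b_2,\beta)=(FF^*)\big((b_2,\beta),(b_0,b_1)\big).$$

Let $Z$ be the symmetric matrix with $\widehat Z=FF^*F$. We compute $T_{210}$ with $N_0=N_2=J$ and $N_1=J^\Gamma$.

Summing $N_0P$ over $a_0,\alpha$ gives $Z(a_2,b_0;a_1,b)$. Summing $N_2Q$ over $b_2,\beta$ gives $Z(a_2,b_0;a,b_1)$. The remaining factor is $J(a_1,b;a,b_1)$. Hence $T_{210}=\operatorname{tr}(JZ^2)$.

Put $p=\|F^*F\|^2$. Then $\operatorname{tr}(JZ)=\|P\|^2=\|Q\|^2=p$. By (2.6) and Propositions 2.5 and 3.2,

$$p^4/(rs)^2\le T_{210}^2\lesssim(rs)^2hp^2.\qquad∎$$

**Corollary 3.5.** *If $\rho\ge0$ on $B\otimes A$, then $\operatorname{tr}(FF^*F\widehat\rho)\lesssim rs\,h^{3/4}\operatorname{tr}\rho$.*

**Proof.** Put $\Psi=F^*F$, and let $E$ be a projection of rank $r'$ on $A$. Apply Proposition 3.4 to $J$ and to its restriction to $EA\otimes B$. This gives

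$$\operatorname{tr}(\Psi^2[E])\le\|\Psi\|\,\|\Psi^{1/2}[E]\Psi^{1/2}\|=\|\Psi\|\,\|[E]\Psi[E]\|\lesssim r'rs^2h^{1/2}.$$

Thus $\nu(\Psi^2)\lesssim rs^2h^{1/2}$ by Lemma 1.7. Taking $S=I$ in (3.3) gives $\nu(FF^*)\lesssim rh$. Now use Lemma 1.6 with $\varphi=F^*$ and $\psi=\Psi$. ∎

## §4. Two Further Test Elements

### A truncated square root of $J$

Let $h=h(J)\ge8$. Let $w(t)$ be $1/rs$ times the sum of the eigenvalues of $J$ that are at least $t$. Then $w\le1$, $w(t)=0$ for $t>d^2$, and $h=\int_0^\infty w(t)\,dt$. So $\int_4^{d^2}w(t)\,dt\ge h/2$, and there is a $\theta\ge4$ with

$$\theta\ge\theta\,w(\theta)\gtrsim h.\tag{4.1}$$

Let $K$ agree with $J^{1/2}$ on the eigenspaces with eigenvalue at least $\theta$, and vanish on the others. Then

$$K^2\le J,\qquad \theta^{1/2}K\le J,\qquad \theta K\le JK,\qquad \|K\|^2\le rs.\tag{4.2}$$

For $X\in\operatorname{End}A$ and $Y\in\operatorname{End}B$, define

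$$L(X)=K^{1/2}(X\otimes I)K^{1/2},\qquad R(Y)=K^{1/2}(I\otimes Y)K^{1/2},$$

$$H_A(X)=\operatorname{tr}_B\big(JK(X\otimes I)J\big),\qquad H_B(Y)=\operatorname{tr}_A\big(JK(I\otimes Y)J\big),$$

where $\operatorname{tr}_A$ and $\operatorname{tr}_B$ are partial traces. Put $G_A=L^*L$ and $G_B=R^*R$. The operators $H_A$ and $H_B$ are self-adjoint, and

$$\langle X,H_AX\rangle=\operatorname{tr}\big((X^T\otimes I)JK(X\otimes I)J\big),$$

$$\langle X,G_AX\rangle=\operatorname{tr}\big((X^T\otimes I)K(X\otimes I)K\big).$$

Hence (4.2) gives the operator inequalities

$$0\le\theta^{3/2}G_A\le H_A,\qquad 0\le\theta^{3/2}G_B\le H_B.\tag{4.3}$$

For the rest of this section, take $V_0=V_3=B$ and $V_1=V_2=A$. Define

$$Q(a_0,b_1,b_2,\alpha)=K(a_0,b_1;\alpha,b_2),\qquad P^\circ(b_0,a_1,a_2,\beta)=K(a_1,\beta;a_2,b_0).$$

Direct substitution in (1.5) gives the maps attached to their marginals.

**Table 4.4**

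| $ij$ | $\widehat\sigma_{ij}$ for $Q$ | $\widehat\rho_{ij}$ for $P^\circ$ |
|---|---|---|
| $01$ | $\widehat{K^2}$ | $L^*R$ |
| $02$ | $R^*L$ | $(\widehat{K^2})^*$ |
| $12$ | $G_B$ | $G_A$ |

In particular, all these maps are completely positive. For an arbitrary $P$, equation (2.1), monotonicity and $K^2\le J$ give

$$\begin{aligned}
\langle J_1J_2\rangle&=\operatorname{tr}(F^*G_BF\widehat\rho_{12}),\\
\langle J_0J_2\rangle&=\operatorname{tr}(FL^*RF\widehat\rho_{02}),\\
\langle J_0J_1\rangle&\le\operatorname{tr}(FF^*F\widehat\rho_{01}).
\end{aligned}\tag{4.5}$$

We always take $N_2=J^\Gamma$ on the last copy of the ordering. The sum over $\alpha,b_2$ in (2.4) is then

$$\sum_{\alpha,b_2}J(a_2,b;\alpha,b_2)K(a_0,b_1;\alpha,b_2)=(JK)(a_2,b;a_0,b_1).\tag{4.6}$$

### The second test element

Define $u$, $v$ and $x$ by

$$rs\,u=\max\{\nu(FG_AF^*),\ \nu(F^*G_BF)\},\qquad v=u+h^{3/4},\qquad x=h^3/d^2.\tag{4.7}$$

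These numbers are unchanged when $A$ and $B$ are interchanged.

**Proposition 4.8.** *Suppose $J$ is maximal. For projections $E$ on $A$ and $E'$ on $B$ of ranks $r'$ and $s'$,*

$$\|H_AF^*[E']\|^2\lesssim r^3s^2s'v,\qquad \|H_BF[E]\|^2\lesssim r^2s^3r'v.\tag{4.9}$$

*Moreover,*

$$v\lesssim h/x+h^{3/4}.\tag{4.10}$$

**Proof.** By Lemma 1.6, each of the first two expressions in (4.5) is at most $rs\,u\|P\|^2$. For the first take $\varphi=\psi=RF$, and for the second take $\varphi=LF^*$ and $\psi=RF$. Corollary 3.5 bounds the third. Since $\|Q\|^2\le rs$, we obtain, for every $P$,

$$\mathcal E(P,Q)\lesssim rs\,v\|P\|^2.\tag{4.11}$$

Now compute $T_{012}$ with $B'=E'B$, $N_0=J$ and $N_1=N_2=J^\Gamma$. By (4.6), the coefficient of $P(b_0,a_1,a_2,\beta)$, for $\beta\le s'$, is

$$\sum(JK)(a_2,b;a_0,b_1)\,J(a_0,b_0;a,\beta)\,J(a,b_1;a_1,b)=\big(H_AF^*(e_{b_0}e_\beta^T)\big)(a_2,a_1).$$

Choose $P$ equal to this coefficient when $b_0,\beta\le s'$, and zero otherwise. Then

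$$T_{012}=\|P\|^2=\|H_AF^*[E']\|^2.$$

Proposition 2.5 and (4.11) give the first half of (4.9). The second half follows by interchanging $A$ and $B$.

Maximality gives $\|F^*[E']\|^2\le rs'h$. Hence by (4.3) and (4.9),

$$\operatorname{tr}(FG_AF^*[E'])\le\theta^{-3/2}\|F^*[E']\|\,\|H_AF^*[E']\|\lesssim s'\cdot rs\cdot r\,\theta^{-3/2}(hv)^{1/2}.$$

By (4.1), $r\theta^{-3/2}\lesssim x^{-1/2}$. Lemma 1.7, applied here and with $A$ and $B$ interchanged, yields $u\lesssim(hv/x)^{1/2}$. Thus $v\lesssim(hv/x)^{1/2}+h^{3/4}$, which implies (4.10). ∎

### The third test element

**Proposition 4.12.** *Whether or not $J$ is maximal, $h^6\lesssim\mathcal E(P^\circ,Q)$.*

**Proof.** We compute $T_{102}$ with $N_0=N_1=N_2=J^\Gamma$. Summing $N_1P^\circ$ over $a_1,\beta$ gives $(JK)(a,b_1;a_2,b_0)$. Put $Z=(JK)^\Gamma$, which is symmetric. Together with (4.6), this gives

$$T_{102}=\sum J(a_0,b;a,b_0)\,Z(a,b_0;a_2,b_1)\,Z(a_2,b_1;a_0,b)=\operatorname{tr}(JZ^2).$$

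Now $\operatorname{tr}(JZ)=\operatorname{tr}\big((2I-J)JK\big)$. Since $\theta\ge4$, summing over the eigenvalues $\mu\ge\theta$ of $J$ gives

$$-\operatorname{tr}(JZ)=\sum_\mu(\mu-2)\mu^{3/2}\ge\tfrac12\,\theta^{3/2}w(\theta)\,rs.$$

By (2.6) and (4.1), $T_{102}\ge\frac14\theta^3w(\theta)^2rs\gtrsim h^3rs$. Apply Proposition 2.5. ∎

**Proposition 4.13.** *If $J$ is maximal, then $\mathcal E(P^\circ,Q)\lesssim d^4\,(h^{1/2}+v/x)$.*

**Proof.** First, $\|P^\circ\|^2\|Q\|^2\le d^4$. By (4.9), both $\|H_AF^*\|$ and $\|H_BF\|$ are $\lesssim d^3v^{1/2}$. Therefore (4.3) gives

$$\langle J_1J_2\rangle=\operatorname{tr}(F^*G_BFG_A)\le\theta^{-3}\|H_BF\|\,\|H_AF^*\|\lesssim d^4v/x.$$

By Table 4.4, (4.5) and monotonicity, both $\langle J_0J_1\rangle$ and $\langle J_0J_2\rangle$ are at most $\operatorname{tr}(L^*RFF^*F)$. Choose a singular value decomposition $FX_k=\lambda_kY_k$, with $\{X_k\}$ and $\{Y_k\}$ orthonormal. Then

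$$\operatorname{tr}(L^*RFF^*F)=\sum_k\lambda_k^3\langle LX_k,RY_k\rangle\le\frac12\sum_k\lambda_k^3\big(\langle X_k,G_AX_k\rangle+\langle Y_k,G_BY_k\rangle\big).$$

By (4.3), Cauchy–Schwarz and Proposition 3.4,

$$\sum_k\lambda_k^3\langle X_k,G_AX_k\rangle\le\theta^{-3/2}\sum_k\lambda_k^2\cdot\lambda_k\|H_AX_k\|\le\theta^{-3/2}\|F^*F\|\,\|H_AF^*\|\lesssim d^4h^{1/4}(v/x)^{1/2}.$$

The same estimate holds for the $Y_k$. Finally, $h^{1/4}(v/x)^{1/2}\le h^{1/2}+v/x$. ∎

## §5. The Lower Bound

**Theorem 5.1.** *There is an absolute constant $c$ such that every real formula of size $[r,s,n]$ with $r,s\le d$ and $d\ge2$ satisfies*

$$n\ \ge\ \frac{rs}{c\,d^{8/11}(\log 2d)^c}.$$

*In particular, a formula of size $[d,d,n]$ has $n\ge d^{14/11-o(1)}$.*

**Proof.** By Proposition 1.4, it suffices to show that $h(J)\lesssim d^{8/11}$ for every composition matrix $J$ with $r,s\le d$. The Grassmannians are compact, so some restriction of $J$ has the largest value of $h$. Replacing $J$ by that restriction, we may assume $J$ is maximal. We may also assume $h=h(J)\ge8$.

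Since $x^2=h^6/d^4$, Propositions 4.12 and 4.13, followed by (4.10), give

$$x^2\lesssim h^{1/2}+\frac vx\lesssim h^{1/2}+\frac h{x^2}+\frac{h^{3/4}}x.$$

Whichever of the last three terms is largest, we conclude that $x^4\lesssim h$. This says $h^{11}\lesssim d^8$. ∎

**Corollary 5.2.** *The same bound holds over every formally real field, and in particular for rational or integer coefficients.*

**Proof.** The existence of a formula of a given size is a first-order statement. A formula over a formally real field is also one over its real closure. By Tarski's theorem, all real closed fields satisfy the same first-order statements as $\mathbb R$. ∎

## §6. Connections with Regular Integer Formulas

In an integer formula, each $f(e_a,e_b)$ is a standard basis vector up to sign. The entry $C(a,b;a',b')$ is $\pm1$ when two distinct cells $(a,b)$ and $(a',b')$ of the multiplication table carry the same basis vector, and it is zero otherwise.

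Take $r=s=d$. The average number of these coincidences within an ordered pair of rows, or of columns, is $h(J)-1$. Suppose no pair has more than $\kappa$ times the average. Then the operator norm of $\widehat C$ is at most $\kappa h(J)$, because this number bounds its absolute row and column sums. Under that spectral condition we can improve the exponent, even for real coefficients.

**Proposition 6.1.** *Suppose a real formula of size $[d,d,n]$ satisfies $\|\widehat C\|_{\rm op}\le\kappa h(J)$, where $\kappa\ge1$. Then $n\gtrsim(d/\kappa)^{4/3}$.*

**Proof.** Put $h=h(J)$ and $x=h^3/d^2$. It suffices to prove $x\lesssim\kappa^4$, so assume $h\ge8$ and $x\ge1$. We use $K$, $P^\circ$ and $Q$ from §4, without passing to a restriction.

In $F=\widehat I+\widehat C$, the two summands have orthogonal ranges, as do their adjoints. Hence

$$\|F^*F\|^2\le d^4+\kappa^2h^2\|C\|^2\le2\kappa^2xd^4.$$

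The map $G_A$ has the same entries as $\widehat K^*\widehat K$, rearranged. By monotonicity and (4.2),

$$\|G_A\|\le\theta^{-1}\|F^*F\|\lesssim\kappa x^{1/2}d^2/h.$$

The same bound holds for $\|G_B\|$, and for $\|R^*L\|\le(\|G_A\|\|G_B\|)^{1/2}$. Also, $\|K^2\|\le\|J\|=dh^{1/2}$.

Equation (2.1) remains valid with $C$ and $\widehat C$ in place of $J$ and $F$. Table 4.4 therefore gives

$$|\langle C_iC_j\rangle|\le\kappa^2h^2\|\widehat\rho_{ij}\|\,\|\widehat\sigma_{ij}\|\lesssim\kappa^4xd^4$$

for all three pairs. By Propositions 2.2 and 4.12, $x^2d^4=h^6\lesssim\kappa^4xd^4$. ∎

We do not know whether the exponent $4/3$ holds without the spectral condition.
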